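\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cs}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title{Global Bound-Preserving Entropy Solutions with Large Data for One-Dimensional Gas Dynamics, Magnetohydrodynamics, and Weakly Relativistic Magnetohydrodynamics}
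\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves the global existence of bounded entropy solutions with large periodic data for the full one-dimensional Euler equations, and for ideal magnetohydrodynamics (MHD) with a transverse field, for every adiabatic index $1<\Gamma<3$. We show that if the data admit a local solution of bounded variation that is continuous almost everywhere and contains one shock, then they admit a global entropy solution. No smallness is assumed. In particular, the result covers all piecewise constant data whose Riemann fans are free of vacuum and include a shock. The solutions conserve mass, momentum, energy and magnetic flux, satisfy all entropy inequalities, and are bound-preserving (BP): density and pressure stay between positive constants for all time. We also obtain global BP entropy solutions of relativistic MHD (RMHD) in the weakly relativistic regime, for piecewise constant data with a shock at every jump and with arbitrary density ratios, pressure ratios and Mach numbers. The proof is by convex integration. Its key step shows that an explicit set of relaxed states, on which the heat flux is unrestricted, is realized by bounded exact solutions. The energy dissipated at one shock then suffices to build a subsolution for all time. The solutions are highly oscillatory and not unique, and we do not claim that they are limits of viscous or numerical approximations.
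\end{abstract}

\section{Introduction}

Relativistic magnetohydrodynamics (RMHD) describes conducting fluids at speeds and temperatures where relativity matters. For a flow with velocity $v$ along the $x$-axis and a transverse magnetic field $\bm B=(B_2,B_3)$, the divergence-free constraint holds automatically, and the equations are
\begin{equation}\label{eq:RMHD}
\partial_t(D,\,m,\,\bm B,\,E)+\partial_x(Dv,\ mv+p_{tot},\ v\bm B,\ m)=0 .
\end{equation}
Here the speed of light is one, $W=(1-v^2)^{-1/2}$, and
\[
D=\rho W,\quad m=(\rho hW^2+|\bm B|^2)v,\quad E=\rho hW^2+|\bm B|^2-p_{tot},\quad p_{tot}=p+\frac{|\bm B|^2}{2W^2}.
\]
We use the ideal equation of state $h=1+\Gamma p/((\Gamma-1)\rho)$. The Newtonian limit of \eqref{eq:RMHD} is
\begin{equation}\label{eq:MHD}
\partial_t(\rho,\,\rho v,\,\bm B,\,E)+\partial_x\big(\rho v,\ \rho v^2+p_{tot},\ v\bm B,\ (E+p_{tot})v\big)=0,
\end{equation}
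with $E=\frac12\rho v^2+\frac{p}{\Gamma-1}+\frac12|\bm B|^2$ and $p_{tot}=p+\frac12|\bm B|^2$. For $\bm B=0$ this is the full Euler system of gas dynamics.

A physical solution must take values in the admissible set $\cG$, defined by $\rho>0$, $p>0$ and, for \eqref{eq:RMHD}, $|v|<1$. It must also satisfy
\begin{equation}\label{eq:entropy}
\partial_t\big(Dg(\kappa)\big)+\partial_x\big(Dv\,g(\kappa)\big)\ge0,\qquad \kappa:=p\rho^{-\Gamma},
\end{equation}
for every continuous nondecreasing $g$, where $D=\rho$ in the case of \eqref{eq:MHD}.

Much is known about enforcing these requirements numerically. Bound-preserving (BP) schemes, whose solutions stay in $\cG$ however strong the waves are, were designed for the Euler equations in \cite{ZS} and for RMHD in \cite{WT,WS}. Ding and Wu \cite{DW} constructed central discontinuous Galerkin schemes with this property and tested them on problems with very large jumps. Fully discrete entropy inequalities have recently been added \cite{CWY,XW}. Behind this work lies a question about the equations themselves. Do they have a solution that stays in $\cG$ and satisfies \eqref{eq:entropy} for all time, when the data are large?

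This is a long-standing open problem already for the Euler equations in one dimension \cite{Daf}. Glimm's theorem \cite{Glimm} requires small total variation. Large data can be treated when the equations reduce to special $2\times2$ systems \cite{Nishida,ST}, and for the isentropic equations by compensated compactness \cite{DiP,LPS,CS}. In the latter case the conservation of energy is given up. For the full system, the theorems of Liu \cite{Liu} and Temple \cite{Temple} require $(\Gamma-1)$ times the total variation to be small, and Schochet's theorem for large data \cite{Sch} is local in time. Once several strong Riemann fans interact, no general bound on the variation or the amplitude is known, and front tracking approximations can blow up \cite{BCZ}.

In several dimensions, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} produces entropy solutions from subsolutions; see \cite{CDK,FKKM} for compressible flow. One dimension is much more rigid. The relevant differential inclusion was formulated by Kirchheim, M\"uller and \v Sver\'ak \cite{KMS}, and it contains no $T_4$ or $T_5$ configurations when the pressure is convex \cite{LP,JT}. Chen, Vasseur and Yu \cite{CVY} constructed non-unique continuous solutions for a class of $2\times2$ systems, without an entropy inequality. Krupa \cite{Krupa} recently carried out one-dimensional convex integration with a strictly convex entropy, for a $p$-system that is not genuinely nonlinear. These works concern uniqueness and regularity, and they do not give existence for prescribed large data.

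This paper uses convex integration to prove existence. Its main results are as follows.
\begin{itemize}
\item For \eqref{eq:MHD} with $1<\Gamma<3$, including the full Euler equations, local existence and one shock imply global existence (Theorem~\ref{thm:N}). This gives global BP entropy solutions for all piecewise constant data whose Riemann fans are vacuum-free and include a shock, and for a class of data of arbitrarily large variation (Corollary~\ref{cor:N}). To our knowledge, these are the first such results for the full system without a smallness condition.
\item For the RMHD system \eqref{eq:RMHD}, we obtain global BP entropy solutions for piecewise constant data with arbitrarily strong shocks, in the weakly relativistic regime (Theorem~\ref{thm:R}).
\item We find an explicit set of relaxed states that can be realized by bounded exact solutions (Theorem~\ref{thm:hull}). The heat flux is arbitrary on this set, because thin and fast compression pulses can carry any amount of energy. The local energy equation thereby reduces to one scalar condition at each time.
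\item We show that the energy dissipated at a single shock pays for a strict subsolution for all time (Propositions~\ref{prop:cone} and~\ref{prop:extend}). No estimate of wave interactions is needed.
\end{itemize}
The passage from subsolutions to solutions follows \cite{MS,DS}. Feeding oscillations with the dissipation of a shock is an idea from \cite{CDK}, and matching the energy with a function of time alone is familiar from \cite{Fei}.

The paper is organized as follows. Section~\ref{sec:pre} introduces relaxed states, and Section~\ref{sec:hull} shows which of them can be realized. Section~\ref{sec:N} treats the Newtonian system and Section~\ref{sec:R} treats RMHD. Section~\ref{sec:con} concludes and lists what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{Entropy Solutions and the Mass Coordinate}

All data are periodic in $x$ with period $\ell$, and $1<\Gamma<3$. A \emph{BP entropy solution} on $[0,T)$, $T\le\infty$, is a measurable function with values in a compact subset of $\cG$ that satisfies the conservation laws and \eqref{eq:entropy} in the sense of distributions, with the initial data included in the weak formulation. It \emph{produces entropy} if the left side of \eqref{eq:entropy} with $g(\kappa)=\kappa$ is not zero.

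Suppose that $\rho_t+(\rho v)_x=0$, where $\rho$, $1/\rho$ and $v$ are bounded. The mass coordinate $y$, given by $y_x=\rho$ and $y_t=-\rho v$, ranges over a circle $\T=\R/M\mathbb Z$. The map $(t,x)\mapsto(t,y)$ is locally bi-Lipschitz. For bounded $a$ and $f$, the relation $a_t+f_y=0$ is equivalent to $(\rho a)_t+(\rho va+f)_x=0$, and likewise for inequalities \cite{Wagner}.

Put $\tau=1/\rho$, $\bm\beta=\bm B/D$, $b=|\bm\beta|^2$ and $\theta=(\kappa,b)$, and define
\[
\pi_\theta(\tau)=\kappa\tau^{-\Gamma}+\frac b{2\tau^2},\qquad
w_\theta(\tau)=\frac{\kappa\tau^{1-\Gamma}}{\Gamma-1}+\frac b{2\tau},\qquad
Y_\theta=w_\theta-\frac{\tau\pi_\theta}2=\frac{(3-\Gamma)\kappa\tau^{1-\Gamma}}{2(\Gamma-1)}+\frac b{4\tau}.
\]
We drop $\theta$ when it is fixed. Then \eqref{eq:MHD} and \eqref{eq:entropy} become
\begin{equation}\label{eq:Lag}
\tau_t=v_y,\qquad v_t+\pi_y=0,\qquad (\tfrac12v^2+w)_t+(\pi v)_y=0,\qquad \bm\beta_t=0,\qquad\kappa_t\ge0 .
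\end{equation}
The functions $\pi$, $w$, $Y_\theta$ and $\tau\pi$ are positive, convex and decreasing in $\tau$, and they are increasing in $\kappa$ and $b$. They tend to $\infty$ as $\tau\to0$ and to $0$ as $\tau\to\infty$. Also $w'=-\pi$, and $Y_\theta/\pi\to0$ as $\tau\to0$. Let $\cs=\sqrt{-\pi'}$. Then
\begin{equation}\label{eq:EOS}
\tau\pi''<4\cs^2,\qquad \tau^2\pi''<12\pi,\qquad 4\pi'\pi'''>5(\pi'')^2 .
\end{equation}
Indeed, $\cs^2$ is a sum of positive multiples of $\tau^{-n}$ with $n\in\{\Gamma+1,3\}$. If $\langle\cdot\rangle$ is the corresponding weighted mean, then $\tau\pi''=\langle n\rangle\cs^2$ and
\[
4\pi'\pi'''-5(\pi'')^2=\cs^4\tau^{-2}\big(4\langle n^2\rangle+4\langle n\rangle-5\langle n\rangle^2\big)\ge\cs^4\tau^{-2}\langle n\rangle(4-\langle n\rangle)>0 .
\]

\subsection{Relaxed States}

A \emph{relaxed state} is a vector $A=(\tau,-v,-P,H,\Phi)\in\R^5$ with $\tau>0$. The first three equations in \eqref{eq:Lag} are equivalent to the linear system
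\begin{equation}\label{eq:lin}
\partial_tA_1+\partial_yA_2=0,\qquad \partial_tA_2+\partial_yA_3=0,\qquad \partial_tA_4+\partial_yA_5=0,
\end{equation}
together with the constraint
\[
A\in K_\theta:=\{P=\pi_\theta(\tau),\ H=\tfrac12v^2+w_\theta(\tau),\ \Phi=Pv\}.
\]
Locally, the solutions of \eqref{eq:lin} are the fields
\begin{equation}\label{eq:pot}
(\psi_{yy},\,-\psi_{ty},\,\psi_{tt},\,f_y,\,-f_t).
\end{equation}
Plane waves have their amplitudes in the cone
\[
\Lambda=\{(a\xi_0^2,\ a\xi_0\xi_1,\ a\xi_1^2,\ a'\xi_0,\ a'\xi_1):\ a,a',\xi_0,\xi_1\in\R\}.
\]
A segment parallel to a vector of $\Lambda$ is a \emph{$\Lambda$-segment}. The \emph{hull} of a set is obtained by adding $\Lambda$-segments between its points, any finite number of times. The hull of an open set is open, since all the segments leading to a point can be translated together.

We use the quantities
\[
R=P-\pi(\tau),\qquad I=H-\tfrac12v^2,\qquad Q=\Phi-Pv,\qquad Y=I-\tfrac12P\tau .
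\]
Thus $R$ is an excess pressure, $I$ is the internal energy and $Q$ is a heat flux. With $\tau_\theta(P)$ the inverse function of $\pi_\theta$, define the open set
\begin{equation}\label{eq:U}
\cU_\theta=\big\{A:\ P>\pi_\theta(\tau),\ \ Y_\theta(\tau)<Y<Y_\theta(\tau_\theta(P))\big\}.
\end{equation}
It places no restriction on $v$ or $Q$. The Eulerian form of a state is
\[
\cT A=(\rho,\ \rho v,\ \rho v^2+P,\ \rho H,\ \rho vH+\Phi),
\]
and it satisfies \eqref{eq:lin} with $x$ in place of $y$.

\begin{lemma}\label{lem:lines}
\begin{enumerate}
\item[(i)] The functions $\tau$, $P$ and $Y$ are affine on $\Lambda$-segments.
\item[(ii)] Let $\Delta$ and a bar denote the difference and the mean of two states. If $\Delta\tau\neq0$ and
\[
\Delta P=-\sigma^2\Delta\tau,\qquad \Delta v=-\sigma\Delta\tau,\qquad \Delta Q=\sigma(\Delta I+\bar P\Delta\tau),
\]
then the states are joined by a $\Lambda$-segment.
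\item[(iii)] The Galilean shifts of $v$ at fixed $(\tau,P,I,Q)$, and the reflection $(v,Q)\mapsto(-v,-Q)$, preserve $\Lambda$-segments.
\item[(iv)] The maps $\cT$ and $\cT^{-1}$ preserve $\Lambda$-segments.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Y=A_4+\frac12(A_1A_3-A_2^2)$, and the quadratic part vanishes on $\Lambda$. This gives (i). For (ii), we have $\Delta P=\sigma\Delta v$, so $\Delta\Phi-\sigma\Delta H=\Delta Q+\bar P\Delta v-\sigma\Delta I=0$. The maps in (iii) are affine in $A$, and their linear parts preserve $\Lambda$.

For (iv), consider a $\Lambda$-segment with $\Delta\tau\ne0$. The quantities $s=v+\sigma\tau$, $P-\sigma v$ and $\Phi-\sigma H$ are constant on it, and $\rho H$ is affine in $\rho$. Hence $Z=\cT A$ moves on a line with $\Delta Z_2=s\Delta Z_1$, $\Delta Z_3=s\Delta Z_2$ and $\Delta Z_5=s\Delta Z_4$. If $\Delta\tau=0$, then $\Delta v=0$, and $\cT$ is affine on the segment with direction in $\Lambda$. The same computation can be read backwards.
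\end{proof}

\subsection{RMHD as a Perturbation}\label{sec:pert}

In \eqref{eq:RMHD}, replace $(v,\bm B,p,t)$ by $(\sqrt\eps v,\sqrt\eps\bm B,\eps p,t/\sqrt\eps)$. Put $W=(1-\eps v^2)^{-1/2}$ and $\mathfrak h=\rho+\eps(\rho w+\pi)$. The equations for $E$, $m$ and $(E-D)/\eps$ say that
\begin{equation}\label{eq:Z}
Z=\Big(\mathfrak hW^2-\eps\pi,\ \ \mathfrak hW^2v,\ \ \mathfrak hW^2v^2+\pi,\ \ \frac{\mathfrak hW^2-\eps\pi-\rho W}\eps,\ \ \frac{\mathfrak hW^2-\rho W}\eps\,v\Big)
\end{equation}
solves the same linear system \eqref{eq:lin} in $(t,x)$. The particle current is
\begin{equation}\label{eq:DJ}
(D,Dv)=(Z_1-\eps Z_4,\ Z_2-\eps Z_5).
\end{equation}

Let $\lambda=(\theta,\eps)$, and let $K^\lambda$ be the surface swept out by $\cT^{-1}Z$ as $(\rho,v)$ varies. We only consider compact ranges of $(\tau,v)$, with $\eps\ge0$ small depending on the range. There $K^\lambda$ is a graph over $(\tau,v)$ that depends smoothly on $\lambda$, and $K^{(\theta,0)}=K_\theta$. Smooth acoustic simple waves with constant $\theta$ satisfy all three equations in \eqref{eq:lin}. Hence $K^\lambda$ has two smooth tangent fields
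\[
r_\pm=(1,\ \sigma_\pm,\ \sigma_\pm^2,\ \mu_\pm,\ \sigma_\pm\mu_\pm)\in\Lambda ,
\]
with $\sigma_\pm=\pm\cs$ at $\eps=0$. A reader interested only in \eqref{eq:MHD} may take $\eps=0$ throughout.

\section{Realization of Relaxed States by Bounded Solutions}\label{sec:hull}

\subsection{States Close to the Constraint}

Let $N=N^\lambda(A)\in\R^3$ be the difference between $(P,H,\Phi)$ and its value at the point of $K^\lambda$ with the same $(\tau,v)$. At $\eps=0$ we have $N=(R,\ I-w,\ Q+vR)$. Along the tangent lines $A+ar_\pm$ at a point $A\in K_\theta$,
\begin{equation}\label{eq:taylor}
R=-\tfrac12\pi''a^2-\tfrac16\pi'''a^3+O(a^4),\qquad I-w=-\cs^2a^2+\tfrac16\pi''a^3+O(a^4),\qquad Q=\mp\cs^3a^2 .
\end{equation}
So for small $\eps$ the vectors $n_\pm=-d^2N(r_\pm,r_\pm)$ and $n_0=(1,0,v)$, which are functions of $(\lambda,\tau,v)$, form a basis. Define $e_\pm$, $z$ and $e$ by
\[
N=\tfrac12(e_+n_++e_-n_-)+zn_0,\qquad e=e_++e_- .
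\]
At $\eps=0$ this reads
\begin{equation}\label{eq:ez}
R=\tfrac12\pi''e+z,\qquad I-w=\cs^2e,\qquad Q=\cs^3(e_+-e_-).
\end{equation}
One may think of $e_\pm$ as the energies of sound waves running in the two directions.

On $K^\lambda$, the functions $e_\pm$ and $z$ vanish, and by construction
\begin{equation}\label{eq:second}
d^2e_\pm(r_\pm,r_\pm)=-2,\qquad d^2e_\mp(r_\pm,r_\pm)=0,\qquad d^2z(r_\pm,r_\pm)=0 .
\end{equation}
At $\eps=0$ we have $z=R-\pi''(I-w)/(2\cs^2)$. Expanding this with \eqref{eq:taylor} and using \eqref{eq:EOS}, we find on $K_\theta$ that
\begin{equation}\label{eq:nondeg}
d^3z(r_\pm,r_\pm,r_\pm)=\frac{4\pi'\pi'''-5(\pi'')^2}{2\pi'}\ne0,\qquad dz(0,0,0,1,\sigma_\pm)=-\frac{\pi''}{2\cs^2}\neq0 .
\end{equation}
Both quantities remain nonzero for small $\eps$. Let
\[
\cC^\lambda=\{A:\ e_\pm>0,\ \ \tfrac14<e_+/e_-<4,\ \ |z|<e^{7/4}\}.
\]

\begin{lemma}[Splitting]\label{lem:split}
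Let $A_0\in K_{\theta_0}$. There is $L>0$ such that, for all small $\delta>0$, the open set
\[
\cV=\{(\lambda,A):\ |\lambda-(\theta_0,0)|<\delta,\ \ A\in\cC^\lambda,\ \ |A-A_0|+L\sqrt e<\delta\}
\]
has the following property. If $(\lambda,A)\in\cV$, then $A$ is the midpoint of a $\Lambda$-segment whose endpoints $A^\pm$ satisfy $(\lambda,A^\pm)\in\cV$ and $e(A^\pm)\le\frac45e(A)$.
\end{lemma}

\begin{proof}
Assume $e_+\ge e_-$; the other case is the same with $r_-$. Put $h^2=e_+/2$. Let $\hat A\in K^\lambda$ have the same $(\tau,v)$ as $A$, so that $|A-\hat A|=O(h^2)$. All constants below are uniform near $((\theta_0,0),A_0)$.

Let $k(s)$ be the integral curve of $r_+$ through $\hat A$, and let $r=k'(0)$ and $r'=k''(0)$. Differentiating $z(k)=0$ twice and $d^2z(k',k')=0$ once gives, at $\hat A$,
\[
dz(r')=0,\qquad d^2z(r,r')=-\tfrac12d^3z(r,r,r)\ne0 .
\]
In the formula for $r_+$, replace $\sigma_+$ by $\sigma_++\alpha\sigma_+'$ and $\mu_+$ by $\mu_++\alpha\mu_+'+\beta$, where primes denote derivatives along $k$. This gives vectors $\tilde r\in\Lambda$ with
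\[
\tilde r=r+\alpha r'+\beta r''+O(\alpha^2+\beta^2),\qquad r''=(0,0,0,1,\sigma_+).
\]
If $\alpha=O(h^{3/2})$ and $\beta=O(h^2)$, Taylor's formula gives
\[
z(A\pm h\tilde r)=\big[z(A)+h^2\alpha\,d^2z_{\hat A}(r,r')\big]\pm h\big[dz_A(r)+\beta\,dz_{\hat A}(r'')+\tfrac16h^2d^3z_{\hat A}(r,r,r)\big]+O(h^4).
\]
By \eqref{eq:nondeg} we can choose $\alpha$ and $\beta$ so that both brackets vanish. They have the assumed sizes, because $z(A)=O(h^{7/2})$ and $dz_A(r)=O(h^2)$. For $A^\pm=A\pm h\tilde r$ we obtain, using \eqref{eq:second},
\[
z(A^\pm)=O(h^4),\qquad e_+(A^\pm)=\tfrac12e_+(A)+O(h^{5/2}),\qquad e_-(A^\pm)=e_-(A)+O(h^{5/2}).
\]
For small $\delta$ it follows that $A^\pm\in\cC^\lambda$ and $e(A^\pm)\le\frac45e(A)$. Finally, $|A^\pm-A|\le Ch\le L(\sqrt{e(A)}-\sqrt{e(A^\pm)})$ if $L$ is large.
\end{proof}

We call such a set $\cV$ a \emph{cusp}, taking $\delta$ so small that $\tau$ is bounded below on it. Given finitely many cusps, take their union and form its hull for each fixed $\lambda$. We call the resulting set of pairs $(\lambda,A)$ \emph{realizable}. It is open and bounded, and $\tau$ is bounded below on it. By Lemma~\ref{lem:split}, each of its states lies in the hull of those of its states, with the same $\lambda$, for which $|N|$ is less than any prescribed positive number.

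\subsection{States Far from the Constraint}

In this subsection $\eps=0$ and $\theta$ is fixed. Let $\cB$ be the set of states $A$ such that $((\theta,0),A)$ lies in some realizable set. It is open and equal to its hull.

There is a second description. A state $A$ lies in $\cB$ if and only if there is a compact set $\mathcal K\subset\{\tau>0\}$ such that, for every $\delta>0$, $A$ lies in the hull of $\mathcal K\cap\cC^{(\theta,0)}\cap\{e<\delta\}$. One direction is Lemma~\ref{lem:split}. For the other, this last set is covered by finitely many cusps when $\delta$ is small.

By \eqref{eq:ez}, the second description is invariant under the symmetries in Lemma~\ref{lem:lines}(iii). We may therefore regard $\cB$ as a set of quadruples $(\tau,P,I,Q)$ that is even in $Q$. Taking $v=0$ and inspecting $\Lambda$, we see that
\begin{equation}\label{eq:convex}
\cB\ \text{is convex in } (I,Q),\ \text{in }(\tau,I),\ \text{and in }P,\ \text{when the other variables are fixed.}
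\end{equation}
In particular, if $(\tau,P,I,Q)\in\cB$, then $(\tau,P,I,Q')\in\cB$ for $|Q'|\le|Q|$. Also
\begin{equation}\label{eq:near}
(\tau,\ \pi+\tfrac12\pi''e,\ w+\cs^2e,\ 0)\in\cB\quad\text{for small }e>0,\text{ locally uniformly in }\tau .
\end{equation}

For states of $\cC^{(\theta,0)}$ with small $e$, \eqref{eq:ez} and \eqref{eq:EOS} give $R>0$ and $Y_\theta(\tau)<Y<2Y_\theta(\tau)$. Since $Y_\theta=o(\pi)$ as $\tau\to0$, for each $\delta>0$ there is $C_\delta$ such that
\begin{equation}\label{eq:bounds}
P>\pi(\tau),\qquad Y>Y_\theta(\tau),\qquad Y<\delta P+C_\delta .
\end{equation}
These conditions are convex in $(\tau,P,Y)$. By Lemma~\ref{lem:lines}(i), they hold on all of $\cB$.

Let $\cB_q=\{(\tau,P,I):(\tau,P,I,q)\in\cB\}$. The projection of $\cB$ to the $(\tau,P)$-plane equals that of $\cB_0$, and we call it $\cP$.

\begin{lemma}[Large pressures]\label{lem:P}
$\cP=\{P>\pi(\tau)\}$.
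\end{lemma}

\begin{proof}
\emph{Step 1.} Let $(\tau,P,I)\in\cB_0$ and $d=I-w(\tau)$. By \eqref{eq:bounds}, $d>R\tau/2>0$. By the intermediate value theorem there is $a>0$ with
\[
I-w(\tau+a)=\tfrac12(P+\pi_*)a,\qquad \pi_*:=\pi(\tau+a).
\]
This says that $d$ equals $Ra/2$ plus the error of the trapezoidal rule for $\int_\tau^{\tau+a}\pi$. By \eqref{eq:EOS}, $d\le da/\tau+\pi(\tau)a^3/\tau^2$. Setting $\mu=\min\{1,(d/(\tau\pi(\tau)))^{1/3}\}$, and recalling that $\tau\pi$ decreases, we get
\[
a\ge\tfrac12\mu\tau,\qquad \pi(\tau)-\pi_*\ge\tfrac13\mu\pi(\tau).
\]
By Lemma~\ref{lem:lines}(ii), our state is joined by a $\Lambda$-segment to a state of $K_\theta$ with volume $\tau+a$, with $\sigma^2=(P-\pi_*)/a$. At the point of this segment with volume $\tau+\delta$, the internal energy is $I-\pi_*\delta-\frac12\sigma^2\delta^2$. So $d$ has increased there by at least $\frac13\mu\pi(\tau)\delta-O(\delta^2)$.

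The far endpoint is not in $\cB$, but we can replace it by an arbitrarily close state \eqref{eq:near}. The condition of Lemma~\ref{lem:lines}(ii) is restored by giving the first state a small heat flux, which is allowed because $\cB$ is open.

We conclude the following. Suppose that $\tau$ ranges in a compact interval, $d\ge d_0>0$ and $I\le I_0$, so that $P<2I_0/\tau$ and $\sigma^2$ is bounded. Then for all sufficiently small $\delta$, uniformly, there is a state of $\cB_0$ with volume $\tau+\delta$, with smaller $I$, and with $d$ larger by at least $\frac14\mu\pi(\tau)\delta$. The two states are joined by a segment in $\cP$.

\emph{Step 2.} Fix $(\tau_1,P_1)$ with $P_1>\pi(\tau_1)$, and let $\tau_0<\tau_1/2$. Start from a state \eqref{eq:near} with volume $\tau_0$ and repeat Step 1. This gives a polygonal path in $\cP$ along which $\tau$ increases as far as we wish.

Put $u=d/(\tau_0\pi(\tau_0))$. While $\tau\le2\tau_0$, each step increases $u$ by at least $\delta\min\{1,u^{1/3}\}/(32\tau_0)$. So, while $u\le1$ and for $\delta$ small, each step increases $u^{2/3}$ by at least $\delta/(100\tau_0)$. Hence
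\[
I>d\ge c\,\tau_0\pi(\tau_0)
\]
at all vertices with $\tau\ge2\tau_0$, where $c>0$ is an absolute constant. The right side tends to infinity as $\tau_0\to0$. By \eqref{eq:bounds}, $I\le(\tau/2+1)P+C_1$. So for small $\tau_0$ the path has a vertex with $\tau\in[\tau_1,2\tau_1]$ and $P>P_1$. Further along, $P<2I/\tau$ tends to zero. Therefore $(\tau_2,P_1)\in\cP$ for some $\tau_2\ge\tau_1$.

By \eqref{eq:near}, $(\tau_3,P_1)\in\cP$ for some $\tau_3$ close to $\tau_\theta(P_1)<\tau_1$. Convexity in $(\tau,I)$ now gives $(\tau_1,P_1)\in\cP$.
\end{proof}

We will twice use the following observation.
\begin{quote}
$(*)$ If $O\subset\R^3$ is open, convex in each coordinate separately, and dense in an open set $O'$, then $O'\subset O$.
\end{quote}
Indeed, finite intersections of open dense sets are dense. So every point of $O'$ lies in a small coordinate box whose eight vertices are in $O$.

\begin{lemma}[Free heat flux]\label{lem:Q}
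$\cB_q=\cB_0$ for every $q\in\R$.
\end{lemma}

\begin{proof}
The set $\cB_0$ is open, and its fibers over $\cP$ are intervals. A partition of unity gives a continuous function $I_*$ on $\cP$ whose graph lies in $\cB_0$. By \eqref{eq:bounds}, $I_*(\tau',P')=\frac12P'\tau'+o(P')$ as $P'\to\infty$.

Let $(\tau,P,I)\in\cB_0$ and $q>0$. For large $\sigma$ and $a\in[\tau/4,3\tau/4]$, put $\tau'=\tau-a$ and $P'=P+\sigma^2a$. By Lemma~\ref{lem:P}, $(\tau',P')\in\cP$. We have
\[
I_*(\tau',P')-I-\tfrac12(P+P')a=\tfrac12\sigma^2a(\tau-2a)+o(\sigma^2),
\]
so the left side vanishes for some such $a$. By Lemma~\ref{lem:lines}(ii), the state $(\tau,P,I,0)$ with $v=0$ is then joined by a $\Lambda$-segment to the state $(\tau',P',I_*,0)$ with $v=\sigma a$.

Along this segment $\Delta H$ is positive and of exact order $\sigma^2$, and $\Delta\Phi=\sigma\Delta H$. Move along it by the fraction $2q/\Delta\Phi=O(\sigma^{-3})$. Then $\Phi$ becomes $2q$, while $\tau$, $v$, $P$ and $H$ change by $O(\sigma^{-1})$. So $(\tau,P,I)$ is a limit of points of $\cB_q$. By \eqref{eq:convex} and $(*)$, $\cB_0\subset\cB_q$. The reverse inclusion and the case $q<0$ follow from \eqref{eq:convex} and evenness.
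\end{proof}

\begin{theorem}[Realizable states]\label{thm:hull}
Every compact subset of $\{((\theta,0),A):A\in\cU_\theta\}$ is contained in a realizable set.
\end{theorem}

\begin{proof}
By compactness it suffices to show $\cU_\theta\subset\cB$. By Lemmas~\ref{lem:Q} and~\ref{lem:lines}, if two points of $\cB_0$ satisfy $\Delta\tau\,\Delta P<0$, then the segment between them in the variables $(\tau,P,Y)$ lies in $\cB_0$. By \eqref{eq:near}, every chord of the curve $\tau\mapsto(\tau,\pi(\tau),Y_\theta(\tau))$ therefore lies in the closure of $\cB_0$.

Fix $(\tau,P)$ with $P>\pi(\tau)$. The line through this point with slope $-\sigma^2$ meets the graph of $\pi$ at two volumes $\tau_1<\tau<\tau_2$. Over $(\tau,P)$, the corresponding chord has
\[
Y=sY_\theta(\tau_1)+(1-s)Y_\theta(\tau_2),\qquad s=\frac{\tau_2-\tau}{\tau_2-\tau_1}.
\]
As $\sigma\to0$, we have $\tau_1\to\tau_\theta(P)$, $\tau_2\to\infty$ and $s\to1$, so $Y\to Y_\theta(\tau_\theta(P))$. As $\sigma\to\infty$, we have $\tau_1\to0$, $\tau_2\to\tau$ and $s\pi(\tau_1)\le P$. Since $Y_\theta(\tau_1)=o(\pi(\tau_1))$, this gives $Y\to Y_\theta(\tau)$. Thus the chords cover all triples allowed by \eqref{eq:U}. Now $(*)$, applied in the variables $(\tau,P,I)$, and Lemma~\ref{lem:Q} finish the proof.
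\end{proof}

\subsection{From Subsolutions to Solutions}

\begin{proposition}\label{prop:CI}
Let $\Omega\subset\R\times\T$ be open and nonempty. Let $(\lambda,\bar A)$ be continuous at almost every point of $\Omega$, with values in a compact subset of a realizable set $\cO$. Then there are infinitely many bounded solutions $\tilde A$ of \eqref{eq:lin} on $\R\times\T$, vanishing outside $\Omega$, such that almost everywhere in $\Omega$
\[
\bar A+\tilde A\in K^\lambda\quad\text{and}\quad(\lambda,\bar A+\tilde A)\in\overline\cO .
\]
The same holds in Eulerian variables, with $\cT K^\lambda$ and $\cT\cO$.
\end{proposition}

\begin{proof}
We follow the Baire category argument of \cite{DS}. By Lemma~\ref{lem:lines}(iv), it is the same in both sets of variables.

Let $(\lambda,A)\in\cO$ and $\delta>0$. We first claim that there is a smooth field $\tilde A$ of the form \eqref{eq:pot}, with potentials compactly supported in the unit square, such that $(\lambda,A+\tilde A)$ stays in $\cO$ and $\int|N^\lambda(A+\tilde A)|<\delta$. Indeed, $A$ is obtained from states with $|N|<\delta/2$ by finitely many $\Lambda$-segments lying in $\cO$. For one segment, take
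\[
\psi=a\,n^{-2}\chi\,\varphi\big(n(\xi_0y-\xi_1t)\big),\qquad f=a'n^{-1}\chi\,\varphi'\big(n(\xi_0y-\xi_1t)\big),
\]
with $\chi$ a cutoff and $\varphi$ smooth and periodic. The field \eqref{eq:pot} equals $\chi\varphi''$ times the direction of the segment, up to $O(1/n)$. So we can make the values stay arbitrarily close to the segment, and arbitrarily close to its endpoints outside a set of small measure. Repeating this on small squares for the subsequent segments proves the claim.

Let $X_0$ be the set of solutions $\tilde A\in C_c^\infty(\Omega)$ of \eqref{eq:lin} for which $(\lambda,\bar A+\tilde A)$ takes values in a compact subset of $\cO$. Its weak-$*$ closure $X$ in $L^\infty$ is compact and metrizable.

Let $\tilde A\in X_0$, and let $\Omega'\subset\Omega$ be bounded and open. At a point of continuity of $(\lambda,\bar A)$, apply the claim to the value of $(\lambda,\bar A+\tilde A)$ at that point. On every sufficiently small square centered there, we may add a rescaled and periodically repeated copy of the resulting field without leaving $X_0$. By Vitali's covering theorem, we obtain elements $\tilde A'\in X_0$, arbitrarily close to $\tilde A$ in $X$, for which $\int_{\Omega'}|N^\lambda(\bar A+\tilde A')|$ is arbitrarily small.

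The identity map from $X$ to $L^2_{loc}$ is a pointwise limit of continuous maps, by mollification. Its points of continuity are therefore dense in $X$. By the previous paragraph, each of them is a strong limit of fields along which $N^\lambda\to0$ in $L^1_{loc}(\Omega)$, so it has the required properties. Since $X$ contains a segment, there are infinitely many such points.
\end{proof}

Let $\theta=(\kappa,b)$ be a function of $(t,y)$ with $b_t=0$ and $\kappa_t\ge0$. A bounded solution $\bar A$ of \eqref{eq:lin} is a \emph{subsolution, strict on the open set $\Omega$}, if the following hold:
\begin{itemize}
\item $\bar A\in K_\theta$ almost everywhere outside $\Omega$;
\item on $\Omega$, the pair $(\theta,\bar A)$ takes values in a compact subset of $\{A\in\cU_\theta\}$;
\item $(\theta,\tau,v,P,H)$ is continuous almost everywhere.
\end{itemize}
It is \emph{regular} if $(\tau,v,P)$ has uniformly bounded variation in $y$ and $(\theta,\tau,v,P,H)$ is uniformly Lipschitz in $t$ with values in $L^1(\T)$.

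\begin{remark}\label{rem:flux}
Two facts about $\Phi$ will be used. First, if $H$ is Lipschitz in $t$ with values in $L^1$ and $\int H\dd y$ is constant, then $\Phi=-\partial_t\int^yH$ is a bounded flux for $H$. Since \eqref{eq:U} does not restrict $\Phi$, nothing more needs to be checked about it.

Second, we may assume that $\Phi$ is continuous almost everywhere. To see this, cover almost all of $\Omega$ by disjoint open squares on which $H$ oscillates by less than $\delta$. In each square, smooth the potential $f$ of $(H,\Phi)$ by mollification and a locally finite partition of unity, keeping its boundary values. This changes $H$ by at most $2\delta$ and $\|\Phi\|_\infty$ by at most $\delta$.
\end{remark}

\section{Global BP Entropy Solutions for Gas Dynamics and MHD}\label{sec:N}

\begin{theorem}[Global existence]\label{thm:N}
Let $1<\Gamma<3$. Suppose that \eqref{eq:MHD} has a BP entropy solution on some interval $[0,T_0)$ that has uniformly bounded variation in $x$, is continuous at almost every point, and produces entropy. Then \eqref{eq:MHD} has infinitely many BP entropy solutions on $[0,\infty)$ with the same initial data.
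\end{theorem}

\begin{corollary}\label{cor:N}
Let the periodic data take values in a compact set $\mathcal K\subset\cG$. Suppose that the Riemann solution at every jump is free of vacuum, and that at least one of them contains a shock. Then a global BP entropy solution of \eqref{eq:MHD} exists in each of the following cases.
\begin{enumerate}
\item[(a)] The data are piecewise constant.
\item[(b)] $\bm B=0$, the data have finite total variation, and they are constant on each side near every jump larger than a certain $\delta(\mathcal K,\Gamma)>0$.
\end{enumerate}
\end{corollary}

Neither the amplitude nor the total variation is restricted. For example, every continuous datum of bounded variation for the Euler equations falls under (b) after an arbitrarily small shock is added. Theorem~\ref{thm:N} also applies to smooth data, whenever a solution of the stated regularity lasts long enough to form a shock.

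For $0\le\vartheta\le1$ and $P\ge\pi_\theta(\tau)$, define
\[
H_\vartheta(\tau,v,P;\theta)=\tfrac12v^2+\tfrac12P\tau+(1-\vartheta)Y_\theta(\tau)+\vartheta\,Y_\theta(\tau_\theta(P)).
\]
This is nondecreasing in $\vartheta$, and $\partial_PH_\vartheta\ge\tau/2$. It equals $\frac12v^2+w_\theta(\tau)$ when $P=\pi_\theta(\tau)$. A state lies in $\cU_\theta$ if and only if $P>\pi_\theta(\tau)$ and $H=H_\vartheta$ for some $\vartheta\in(0,1)$.

\subsection{A Strict Subsolution from One Shock}

Write the local solution in the mass coordinate as $A^\circ=(\tau,-v,-P^\circ,H^\circ,\Phi^\circ)$, with parameters $\theta^\circ=(\kappa,b)$. By the equations and the variation bound, it is Lipschitz in $t$ with values in $L^1$.

By the chain rule for BV functions, the entropy production is concentrated on the jump set \cite{Daf}. So there is a point about which the rescaled solutions converge in $L^1_{loc}$ to a single shock, with some speed $\sigma_0\ne0$, across which $\kappa$ increases. We move this point to the origin and keep the local solution for $t\le0$.

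\begin{proposition}\label{prop:cone}
There are $t_1>0$ and a regular subsolution on $[0,t_1]\times\T$ that agrees with the local solution at $t=0$ and is strict on an open set $\Omega\supset(t_1/2,t_1)\times\T$.
\end{proposition}

\begin{proof}
\emph{Step 1: withholding entropy.} Fix $L>|\sigma_0|$, and for $|y|\le M/2$ put
\[
\hat\kappa(t,y)=\kappa(\min\{t,|y|/L\},\,y),\qquad\theta=(\hat\kappa,b).
\]
Then $\hat\kappa\le\kappa$, and $\hat\kappa$ is nondecreasing in $t$ and Lipschitz in $t$ with values in $L^1$. For almost every $L$ it is continuous almost everywhere. The energy set free is
\[
s(t)=\int\big(Y_{\theta^\circ}(\tau)-Y_\theta(\tau)\big)\dd y=\frac{3-\Gamma}{2(\Gamma-1)}\int_{|y|<Lt}(\kappa-\hat\kappa)\tau^{1-\Gamma}\dd y .
\]
The rescaled solutions converge to the shock at each fixed time, since they are uniformly Lipschitz in time. The rescaled values $\kappa(|y|/L,y)$ converge in mean to the initial values on the two sides of the shock, because they lie between $\kappa(0,y)$ and $\kappa(t,y)$ for $|y|/L<t<|y|/|\sigma_0|$. Hence $s(t)/t\to s_0>0$ as $t\to0$.

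\emph{Step 2: a spreading pressure plateau.} Let $X(t,y)$ be the Eulerian position, with $X(0,0)=0$. Given $\delta_1>0$, choose $\Xi$, smooth on $[0,M]$, such that
\[
\Xi(0)=0,\qquad\Xi(y+M)=\Xi(y)+\ell,\qquad |\Xi(y)-X(0,y)|\le\delta_1|y|\ \text{ for }|y|\le M,
\]
and $\frac12\min\tau\le\Xi'\le2\max\tau$. This is possible because $\tau(0,\cdot)$ has one-sided limits. For $\omega>0$ and large $\sigma$, put
\[
\eta=\frac\omega\sigma,\qquad t_1=\frac\ell\sigma,\qquad \psi=-\eta t^2(1-\xi^2)_+^2,\qquad\xi=\frac{\Xi(y)}{\sigma t}.
\]
The function $\psi$ is $C^{1,1}$ for $t\le t_1$; the corner of $\Xi$ at $0$ does no harm because $\psi$ is even in $\xi$. Add $(\delta\tau,\delta v,\delta P)=(\psi_{yy},\psi_{ty},-\psi_{tt})$ and its periodic translates to $(\tau,v,P^\circ)$, and call the result $(\bar\tau,\bar v,\bar P)$. The added terms vanish for $|\xi|>1$, and for $|\xi|<1$
\[
\delta P=\eta(2+6\xi^4),\qquad\delta v=O(\eta/\sigma),\qquad\delta\tau=O(\eta/\sigma^2).
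\]
Let $\Omega$ be the image of $\{|\xi|<1\}$ in $(0,t_1)\times\T$. It contains $(t_1/2,t_1)\times\T$ and, for large $\sigma$, the cone $|y|<Lt$. For large $\sigma$ we have $\bar P\ge\pi_\theta(\bar\tau)+\eta$ on $\Omega$.

\emph{Step 3: matching the energy.} Write
\[
\int_\T\big(H_\vartheta(\bar\tau,\bar v,\bar P;\theta)-H^\circ\big)\dd y=F_0(t)+\vartheta F_1(t).
\]
The integrand vanishes outside $\Omega$. The section of $\Omega$ at time $t$ has length comparable to $\sigma t$. Hence $c_1\omega t\le F_1(t)\le Ct$, where $c_1>0$ depends only on the bounds of the local solution. Moreover,
\[
F_0(t)=-s(t)+\tfrac12\int_\R\tau\,\delta P\dd y+O(\eta t).
\]
Use $\tau\dd y=\mathrm dX$ and $\xi=X/(\sigma t)+O(\delta_1+1/\sigma)$. Since $\int_{-1}^1(2+6\xi^4)\dd\xi=32/5$, we get
\[
F_0(t)/t=-s_0+\tfrac{16}5\omega+O(\delta_1)+o(1)\qquad\text{as }\sigma\to\infty,
\]
uniformly for $0<t\le t_1$.

Choose $\omega$ so that $\nu:=s_0-\frac{16}5\omega$ satisfies $0<\nu<c_1\omega/2$. Then choose $\delta_1$ small, and finally $\sigma$ large, so that $\nu t/2\le-F_0(t)\le3\nu t/2$. The function $\vartheta(t)=-F_0/F_1$ then takes values in $[c,\frac34]$ for some $c>0$. Set $\bar H=H_{\vartheta(t)}(\bar\tau,\bar v,\bar P;\theta)$.

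The functions $F_0$ and $F_1$ are Lipschitz, so $|\vartheta'|\le C/t$. In $\bar H$, the coefficient of $\vartheta$ has $L^1$ norm $F_1\le Ct$. Hence $\bar H$ is Lipschitz in $t$ with values in $L^1$. Let $f=\int^y(\bar H-H^\circ)$, with the integral starting at the point where $\Xi=-\ell/2$. Then $f$ is periodic and Lipschitz, and it vanishes outside $\Omega$. The flux $\bar\Phi=\Phi^\circ-f_t$ completes the subsolution.
\end{proof}

\subsection{Extension to All Times}

\begin{proposition}\label{prop:extend}
Let a regular subsolution be strict on $(t_0,t_1)\times\T$. For almost every $t_*\in(t_0,t_1)$, its restriction to $t\le t_*$ extends to a regular subsolution that is strict on $(t_0,\infty)\times\T$, with $\theta=\theta_*(y):=\theta(t_*,y)$ for $t\ge t_*$.
\end{proposition}

\begin{proof}
Choose $t_*$ so that the subsolution is continuous at $(t_*,y)$ for almost every $y$. Let $E_0=\int H\dd y$, which is constant. Since the subsolution is strict and $\theta_*\le\theta$ for $t\ge t_*$, there are $\eta,s>0$ such that
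\[
P\ge\pi_{\theta_*}(\tau)+\eta,\qquad\int H_0(\tau,v,P;\theta_*)\dd y\le E_0-3s\qquad\text{on }[t_*,t_1].
\]
Divide $[t_*,t_1]$ into four equal intervals $J_1,\dots,J_4$. In Steps 1--3 we construct a solution $(\tau,v,P)$ of the first two equations in \eqref{eq:lin} on $[t_*,\infty)$. It is unchanged on $J_1$, has the regularity and the uniform bounds required of a regular subsolution, and satisfies
\begin{equation}\label{eq:goal}
P\ge\pi_{\theta_*}(\tau),\qquad\int H_0(\tau,v,P;\theta_*)\dd y\le E_0-s .
\end{equation}

\emph{Step 1: making room at the contacts.} The function $\theta_*$ is Riemann integrable. So there are a smooth $\theta^\sharp$ and $\mu>0$ such that, componentwise,
\begin{equation}\label{eq:sharp}
\theta^\sharp(y')\ge\theta_*(y)\qquad\text{whenever }|y-y'|\le\mu,
\end{equation}
with $\|\theta^\sharp-\theta_*\|_{L^1}$ arbitrarily small and $\theta^\sharp$ uniformly bounded. On the range of $\tau$ we have $\pi_{\theta^\sharp}\le(1+C|\theta^\sharp-\theta_*|)\pi_{\theta_*}$. Since $\tau\pi$ decreases, it follows that
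\[
\pi_{\theta^\sharp}(\tau+G)\le\pi_{\theta_*}(\tau)\qquad\text{if }G\ge C'|\theta^\sharp-\theta_*| .
\]
Choose such a $G(y)$, smooth and uniformly bounded, with small mean $\bar G$.

Add the field \eqref{eq:pot} with $\psi=\chi(t)\Psi(y)$. Here $\Psi$ is periodic with zero mean and $\Psi''=G-\bar G$, and $\chi$ rises smoothly from $0$ to $1$ in the first half of $J_2$. This adds $\chi(G-\bar G)$ to $\tau$ and changes $v$ and $P$ by $O(\bar G)$. If $\bar G$ is small, then \eqref{eq:goal} holds on $[t_*,t_1]$, and where $\chi=1$ we have
\begin{equation}\label{eq:step1}
P\ge\pi_{\theta^\sharp}(\tau)+\eta/2,\qquad\int H_0(\tau,v,P;\theta^\sharp)\dd y\le E_0-2s .
\end{equation}

\emph{Step 2: a weak continuation.} We pass to the Eulerian variables $(\rho,m,\Pi)=(\rho,\rho v,\rho v^2+P)$. Put $\mathsf p(\rho;\theta)=\pi_\theta(1/\rho)$ and $\mathsf y(\rho;\theta)=\rho Y_\theta(1/\rho)$. Both are nonnegative combinations of $\rho^\Gamma$ and $\rho^2$. Thus they are convex in $\rho$ and increasing in $\theta$, and
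\[
\rho H_0=\tfrac12\Pi+\mathsf y(\rho;\theta).
\]

For $t\ge t_1$, consider a periodic chain of $n$ particles of mass $h=M/n$:
\[
h\ddot X_j=\pi_{j-1}-\pi_j,\qquad \pi_j=\pi_{\theta^\sharp(jh)}(\tau_j),\qquad\tau_j=(X_{j+1}-X_j)/h .
\]
The initial positions are those of the labels $jh$ at time $t_1$, and the initial velocities are the cell averages of $v$. The energy $h\sum_j(\frac12\dot X_j^2+w_{\theta^\sharp(jh)}(\tau_j))$ is conserved. Since $w(0+)=\infty$, the particles never collide and the motion is global. By \eqref{eq:step1}, the energy is at most $E_0-2s+o(1)$ as $n\to\infty$. The measures
\[
\rho^n=h\sum_j\delta_{X_j},\qquad m^n=h\sum_j\dot X_j\delta_{X_j},\qquad\Pi^n=h\sum_j\dot X_j^2\delta_{X_j}+\sum_j\pi_j\mathbf 1_{(X_j,X_{j+1})}
\]
satisfy $\rho_t+m_x=0$ and $m_t+\Pi_x=0$ exactly, and their masses at each time are bounded by the energy and $M$.

The densities $\sum_j\tau_j^{-1}\mathbf 1_{(X_j,X_{j+1})}$ are bounded in $L^\Gamma$. Their mass coordinates are therefore uniformly H\"older in $x$, and they differ by at most $h$ from those of $\rho^n$, which are uniformly Lipschitz in $t$ with values in $L^1$. So along a subsequence the mass coordinates converge locally uniformly to a uniformly continuous function $y$, and the measures converge weakly to some $(\rho,m,\Pi)$. By the lower semicontinuity of convex functionals,
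\begin{equation}\label{eq:weak}
\Pi\ge\frac{m^2}\rho+\mathsf p(\rho;\theta^\sharp(y)),\qquad\int\Big(\frac\Pi2+\mathsf y(\rho;\theta^\sharp(y))\Big)\dd x\le E_0-2s\quad\text{for a.e. }t,
\end{equation}
where $\Pi$ is a measure. At $t=t_1$, the limit has the same $(\rho,m)$ as the field of Step 1. We join the two into one solution of the linear equations, which satisfies \eqref{eq:weak} from the middle of $J_2$ on.

\emph{Step 3: smoothing.} Write $(\rho,m,\Pi)=(\phi_{xx},-\phi_{tx},\phi_{tt})$ with $\phi_x=y$. Let $\bar\rho$ and $\bar m$ be the spatial means, and let $\bar\Pi=\bar m^2/\bar\rho+\mathsf p(\bar\rho;\max\theta^\sharp)$, with the maximum taken componentwise. Let $\bar\phi$ be a quadratic potential of this constant state such that $\bar\phi-\phi$ is periodic in $x$. Then $|\bar\phi_x-y|\le M$.

Take an even space-time mollifier $j_\delta\ge0$ supported in the ball of radius $\delta$, and a smooth $\chi_1(t)$ that rises from $0$ to $1$ in $J_3$. Put
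\[
\phi'=(1-\nu)\,\phi*j_\delta+\nu\bar\phi,\qquad\phi^{new}=\phi+\chi_1(\phi'-\phi).
\]
The difference $\phi'-\phi$ is periodic in $x$. For small $\delta$ and $\nu$, the new mass coordinate $y^{new}(t,x)=\phi^{new}_x(t,x)$ is within $\mu$ of $y(t',x')$ for all $(t',x')$ within distance $\delta$ of $(t,x)$. By \eqref{eq:sharp}, at all such points we may replace $\theta^\sharp(y(t',x'))$ in the convex expressions of \eqref{eq:weak} by the smaller constant $\theta_*(y^{new}(t,x))$.

Apart from terms containing derivatives of $\chi_1$, the new fields are averages of the old fields over these points and of the constant state. Jensen's inequality therefore gives the pressure inequality in \eqref{eq:goal}, and the energy bound $E_0-2s+O(\nu)$.

The terms containing derivatives of $\chi_1$ are supported in $J_3$. There $\phi$ is $C^{1,1}$, so they are uniformly $O(\delta+\nu)$. Near $J_3$ the fields and $1/\rho$ are bounded, and \eqref{eq:step1} provides the margin $\eta/2$. So these terms are absorbed, and \eqref{eq:goal} holds for small $\delta$ and $\nu$.

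After $J_3$ the new fields are smooth, with derivatives bounded uniformly in time, and $\rho\ge\nu\bar\rho$. On $J_3$ they are Lipschitz combinations of smooth fields and the old ones. Uniformly bounded variation in space, together with Lipschitz continuity in $t$ with values in $L^1$, is preserved by the change between $x$ and the mass coordinate. So the new fields have the required regularity in the coordinate $y^{new}$.

\emph{Step 4: restoring the energy.} At time $t_*$ we have $H=H_{\vartheta_0(y)}$, where $\vartheta_0$ takes values in a compact subset of $(0,1)$. Let $\vartheta(t,y)$ decrease linearly from $\vartheta_0(y)$ to a small constant $\vartheta_1>0$ during a short interval $[t_*,t_*+\delta_2]\subset J_1$, and stay constant afterwards. Define $r(t)$ by
\[
\int H_{\vartheta(t,y)}(\tau,v,P+r(t);\theta_*)\dd y=E_0 .
\]
The left side increases in $r$ at a rate at least $\ell/2$, and $r(t_*)=0$. On $[t_*,t_*+\delta_2]$, its value at $r=-\eta/2$ is at most $E_0-\eta\ell/4+O(\delta_2)<E_0$, so $r>-\eta/2$ there. Afterwards its value at $r=0$ is at most $E_0-s+O(\vartheta_1)\le E_0-s/2$, so $r\ge c>0$. Thus $r$ is well defined, bounded and Lipschitz.

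Adding a function of $t$ to $P$ does not affect \eqref{eq:lin}. With the pressure $P+r$, the energy $H=H_\vartheta$ and the flux of Remark~\ref{rem:flux}, we obtain the required subsolution.
\end{proof}

\subsection{Proof of the Global Existence Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:N}]
Propositions~\ref{prop:cone} and~\ref{prop:extend} give a global subsolution that agrees with the local solution up to the time of the chosen shock point. By Remark~\ref{rem:flux}, Theorem~\ref{thm:hull} and Proposition~\ref{prop:CI}, there are infinitely many solutions $A$ of \eqref{eq:lin} that agree with it up to that time and satisfy $A\in K_\theta$ almost everywhere. They are bounded, and $\tau$ is bounded below. The function $\kappa$ is nondecreasing in $t$ and lies between positive constants. Keeping $\bm\beta$ equal to its initial value, we have solutions of \eqref{eq:Lag}. In Eulerian variables, they are BP entropy solutions on $[0,\infty)$.
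\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:N}]
In case (a), the Riemann solutions placed side by side form the local solution required by Theorem~\ref{thm:N}.

For (b) we use the theory of strictly hyperbolic systems with genuinely nonlinear or linearly degenerate fields \cite[Chapters 7--10]{Bre}. Data of small total variation have an entropy solution of uniformly bounded variation, which depends on the data with finite speed of propagation. It is continuous outside countably many points and Lipschitz curves, and its blow-up at each point is the solution of the corresponding Riemann problem. If $\delta(\mathcal K,\Gamma)$ is small, then every point other than the large jumps has a neighborhood on which the data are small in this sense. These solutions and the Riemann solutions at the large jumps patch together for a short time. The blow-up at one initial point contains a shock, so the local solution produces entropy.
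\end{proof}

\begin{remark}
The solutions do not have bounded variation in general, and there is no conflict with the uniqueness theorems for BV solutions \cite{Bre} or for solutions with strong traces \cite{CKV}. The strong traces proved in \cite{Tal} concern $2\times2$ systems, which have many more entropies.
\end{remark}

\section{Global BP Entropy Solutions for RMHD}\label{sec:R}

\begin{theorem}[Global existence for RMHD]\label{thm:R}
Let $1<\Gamma\le2$, and let $(\rho_0,v_0,\bm B_0,p_0)$ be periodic, piecewise constant and nonconstant, with $\rho_0,p_0>0$. Suppose that the Riemann solution of \eqref{eq:MHD} at each jump contains a shock. Then there is $\eps_0>0$ such that, for $0<\eps<\eps_0$, the RMHD system \eqref{eq:RMHD} with primitive data
\[
(\rho_0,\ \sqrt\eps\,v_0,\ \sqrt\eps\,\bm B_0,\ \eps p_0)
\]
has infinitely many BP entropy solutions on $[0,\infty)$. They satisfy \eqref{eq:entropy} with equality.
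\end{theorem}

The scaling does not weaken the waves: density ratios, pressure ratios, Mach numbers and the plasma beta are arbitrary and do not become small with $\eps$. The hypothesis holds, for example, at a jump where $v_0$ decreases, or where $v_0$ is continuous and $p_{tot}$ is not. A Riemann solution that contains a shock has no vacuum.

\begin{proof}
We construct a Newtonian subsolution and show that a small correction of it is a relativistic one. Let the jumps be at $x_j$, with mass coordinates $y_j$. Let $\theta(y)$ be the initial step function, equal to $\theta_j$ on $(y_j,y_{j+1})$.

\emph{Step 1: a cone at each jump.} Repeat the proof of Proposition~\ref{prop:cone} for the Riemann solution at $y_j$, with $L$ larger than all of its wave speeds. Then $\hat\kappa$ is the initial entropy, and $s(t)=s_jt$ with $s_j>0$. This time take $t_1=1/\sigma$ and $\Xi=(y-y_j)/d_j^\pm$ for $\pm(y-y_j)>0$, where $d_j^\pm$ is three quarters of the distance to the next jump on that side.

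Everything is self-similar. If $\tau_j^\pm$ are the initial volumes on the two sides, then
\[
F_0(t)/t=-s_j+\tfrac85\omega_j(\tau_j^-d_j^-+\tau_j^+d_j^+)+O(1/\sigma).
\]
So we can choose $\omega_j$ as before, and we get a constant $\vartheta_j\in[c,\frac34]$, with $c$ independent of $\sigma$.

Add all the resulting perturbations to the local solution. For large $\sigma$, the cones overlap only where the local solution is constant, and they cover $\T$ for $t>\frac23t_1$. The three inequalities in \eqref{eq:U} are given by smooth functions of $(\tau,v,P,H)$ that vanish on $K_\theta$. In an overlap, each perturbation changes these variables by $O(1/\sigma)$ and makes the three functions at least $c'/\sigma$. The sum of two perturbations therefore makes them at least $c'/\sigma-O(1/\sigma^2)>0$.

Proposition~\ref{prop:extend} now gives a global regular subsolution with parameters $\theta(y)$. It is strict on the union $\Omega$ of the cones and the set $\{t>\frac23t_1\}$. Outside $\Omega$ it equals the constant initial states.

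\emph{Step 2: layers around the contacts.} The contacts will move slightly when $\eps>0$. So we arrange that, near them, the state is admissible for the parameters on both sides.

The pressure of the subsolution stays in a compact interval $[P_-,P_+]\subset(0,\infty)$. Choose $Y_*>0$, and then $G>0$, so that for all $j$
\[
Y_*<Y_{\theta_j}(\tau_{\theta_j}(P_-/2)),\qquad Y_{\theta_j}(G)<Y_*,\qquad \pi_{\theta_j}(G)<P_-/2 .
\]
Then every state with $\tau\ge G$, $P\ge P_-/2$ and $Y=Y_*$ lies in every $\cU_{\theta_j}$.

Let $a(t)>0$ be smooth for $t>0$, equal to $t$ for small $t$ and constant for large $t$, and such that the zones $|y-y_j|<a(t)$ are disjoint and lie in $\Omega$. For small $\delta$, let $\Psi\in C^{1,1}$ be supported in $[-1,1]$, with $\Psi''=G$ on $(-\delta,\delta)$, $\Psi''=O(\delta)$ elsewhere, and $\|\Psi\|_{C^1}=O(\delta)$. Add the field \eqref{eq:pot} with
\[
\psi=a(t)^2\Psi(\zeta),\qquad\zeta=(y-y_j)/a(t).
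\]
This adds $G$ to $\tau$ in the layer $|\zeta|<\delta$. All other changes in $(\tau,v,P)$ are $O(\delta)$, because $\zeta\Psi''=O(\delta)$.

In the layer, redefine $H$ so that $Y=Y_*$. On $\delta<|\zeta|<1$, add to $H$ a function of $t$ of size $O(\delta)$ that restores its integral over the zone. The new $H$ is still Lipschitz in $t$ with values in $L^1$, so a bounded correction of $\Phi$ supported in the zone restores \eqref{eq:lin}. Fix $\delta$ small, and apply Remark~\ref{rem:flux}.

Let $\bar Z$ be the Eulerian form of the resulting subsolution, with mass coordinate $y$ and total mass $M$. There is $c>0$ such that, for each $j$, the state $\cT^{-1}\bar Z$ stays in a compact subset of $\cU_{\theta_j}$ on
\begin{equation}\label{eq:strip}
\Omega\cap\big\{y_j-c\min(t,1)<y<y_{j+1}+c\min(t,1)\big\}.
\end{equation}

\emph{Step 3: the relativistic correction.} We use the scaled variables of Section~\ref{sec:pert}. On each initial interval, the relativistic state \eqref{eq:Z} and its parameters $\theta_j^\eps$ differ from the Newtonian ones by $O(\eps)$.

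There is a periodic solution $\Delta Z=O(\eps)$ of \eqref{eq:lin}, continuous almost everywhere, that equals these constant differences outside $\Omega$ and has the corresponding initial values. To construct it, integrate the differences to quadratic potentials $\psi$ and linear potentials $f$, one pair for each interval. Choose the constants so that $\psi$, $\nabla\psi$ and $f$ agree at the points $(0,x_j)$. Near each such point, interpolate between the two sides with a cutoff that is homogeneous of degree zero and varies only inside the cone. After subtraction of the constant solution with the same spatial means of $(\Delta Z_1,\Delta Z_2,\Delta Z_4)$, the potentials can be taken periodic. Cut them off in time within $(\frac23t_1,t_1)$, and add the constant solution back.

Put $Z^\eps=\bar Z+\Delta Z+(0,0,0,0,q(t))$, with $q=0$ for $t<t_1$. This solves \eqref{eq:lin}. Following \eqref{eq:DJ}, define
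\[
(D,J)=(Z^\eps_1-\eps Z_4^\eps,\ Z_2^\eps-\eps Z_5^\eps),\qquad M^\eps=\int D\dd x .
\]
For $t\ge t_1$, choose $q(t)$ so that $\int J\dd x=(M^\eps/M)\int\bar Z_2\dd x$. This $q$ is continuous almost everywhere and bounded uniformly in $t$ and $\eps$. Since \eqref{eq:U} does not restrict the energy flux, on \eqref{eq:strip} the state $\cT^{-1}Z^\eps$ lies within $O(\eps)$ of a compact subset of $\cU_{\theta_j}$ that is independent of $\eps$.

Let $y^\eps$ be the potential of $(D,J)$, and let $y_j^\eps=y^\eps(0,x_j)$. The function $y^\eps-(M^\eps/M)y$ is periodic in $x$ and has Lipschitz constant $O(\eps)$. By the choice of $q$, its spatial mean is constant for $t\ge t_1$. Hence $|y-y_j|\le C\eps\min(t,1)$ on the curve $y^\eps=y_j^\eps$. For small $\eps$, the set
\[
\Omega_j=\Omega\cap\{y_j^\eps<y^\eps<y_{j+1}^\eps\}
\]
is therefore contained in \eqref{eq:strip}.

\emph{Step 4: conclusion.} Realizable sets are open in $(\lambda,A)$. So by Theorem~\ref{thm:hull}, for small $\eps$ the pair $((\theta_j^\eps,\eps),\cT^{-1}Z^\eps)$ takes values on $\Omega_j$ in a compact subset of a realizable set. Apply Proposition~\ref{prop:CI} in Eulerian variables on each $\Omega_j$. We obtain infinitely many bounded solutions of \eqref{eq:lin} that have the form \eqref{eq:Z} almost everywhere, with parameters $\theta_j^\eps$ between the curves $y^\eps=y_j^\eps$ and $y^\eps=y_{j+1}^\eps$. Their primitive variables lie in a compact subset of $\cG$, and they conserve $D$, $m$ and $E$.

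Let $\gamma$ be any function that is constant between consecutive curves. The field $\gamma\,(D,J)$ is divergence-free before the perturbation, because $\gamma$ is a function of $y^\eps$. The perturbation made in $\Omega_j$ is divergence-free on the whole space and vanishes outside $\Omega_j$, where $\gamma$ is constant. So $(\gamma D)_t+(\gamma Dv)_x=0$ for the final solution. Taking for $\gamma$ the initial values of $\bm\beta$ gives the equation for $\bm B=\bm\beta D$. Taking $\gamma=g(\kappa)$ gives \eqref{eq:entropy} with equality.
\end{proof}

\section{Conclusions}\label{sec:con}

BP schemes keep numerical solutions admissible for arbitrarily large data, but it was not known whether the full one-dimensional equations have global admissible solutions for such data. We have shown that they do, for gas dynamics and for MHD with a transverse field, whenever a local solution of bounded variation that is continuous almost everywhere contains a shock. We have also treated piecewise constant data for weakly relativistic RMHD. The argument rests on Theorem~\ref{thm:hull}, which frees the energy flux, and on the fact that one shock supplies enough energy to keep a subsolution strict for all time.

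Several questions remain open. We have not treated data whose local solution never produces entropy, a nonzero normal magnetic field, or strongly relativistic data. In the last case the speed of light limits the energy flux, and Lemma~\ref{lem:Q} cannot hold in its present form. Finally, our solutions store the dissipated energy in oscillations and are not unique. Whether vanishing viscosity limits, or the schemes of \cite{DW}, converge to entropy solutions for large data is not settled here.

\end{document}
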